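# Triangles of Basic Classes and Quiver Monopoles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a triangle inequality for the Seiberg–Witten basic classes of every closed four-manifold with $H_1=0$ and $b_2^+>1$. After exceptional classes are split off, any three basic classes satisfy $(x-y)\cdot(x-z)\ge 0$. This extends the positivity of intersections of holomorphic curves to manifolds with no symplectic form. It gives a sharp topological upper bound on the number of basic classes modulo null directions, and it restricts $c_1^2$. The proof uses $U(2)\times U(2)$ monopoles. We also indicate which superconformal point should be responsible.

## 1. Introduction

Mariño, Moore and Peradze [1] argued that a twisted gauge theory stays regular at a superconformal point, and that this restricts the Seiberg–Witten invariants of all four-manifolds. The simplest such point gave them linear sum rules and a lower bound on the number of basic classes. They asked what other superconformal points imply.

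The linear rules have since been derived from $PU(2)$ monopoles, subject to hypotheses on the lower Uhlenbeck strata [2,3], and from Mochizuki's formula [4]. He, Li and Wang have proved that all basic classes have the same square [5]. The intersection numbers of *different* basic classes are understood for Kähler and symplectic manifolds, through holomorphic curves [7,8]. In this paper we show that the positivity which those curves provide needs no such structure.

We localize a circle action on a moduli space of nonabelian monopoles, as proposed in [9]. As in [2], we arrange that only the top Uhlenbeck level contributes. The large perturbation is borrowed from Taubes [8], and the linear algebra is that of quiver varieties [10]. The new ingredients are the choice of gauge theory, an estimate that isolates a compact part of its moduli space, and a treatment of the lower levels that uses no gluing theorem.

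Sections 2–4 contain the results and section 5 the analysis. Section 6 describes the physical picture and is not used in any proof.

## 2. Non-obtuse manifolds

Throughout, $X$ is a closed, connected, oriented, smooth four-manifold with $H_1(X;\mathbb Z)=0$ and $b_2^+>1$. Put
$$\chi_h=\tfrac14(\chi+\sigma),\qquad c_1^2=2\chi+3\sigma .$$
A $\mathrm{Spin}^c$ structure is determined by a characteristic class $x\in H^2(X;\mathbb Z)$. We write $S_x^\pm$ for its spinor bundles. Its monopole moduli space has dimension $(x^2-c_1^2)/4$. It defines a homology class in the space $\mathcal C_x\simeq\mathbb{CP}^\infty$ of irreducible configurations modulo gauge, and $SW(x)$ is the coefficient of this class.

The set $\mathcal B$ of basic classes, those with $SW(x)\ne0$, is finite and invariant under $x\mapsto -x$ [7]. We assume it is nonempty and denote its convex hull by $\Pi$. The simple type theorem [5] says that
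$$x\in\mathcal B\ \Longrightarrow\ x^2=c_1^2. \tag{2.1}$$
We use only this statement, as recorded in [6, Theorem 2.1], and have not compared our method with that of [5]. One may instead regard (2.1) as a hypothesis, as in [1].

**Definition 2.1.** $X$ is *non-obtuse* if there are integral classes $E_1,\dots,E_k$, $k\ge0$, with $E_i\cdot E_j=-\delta_{ij}$, such that:

(a) $\Pi=\bar\Pi+\sum_i[-E_i,E_i]$ for a polytope $\bar\Pi$ orthogonal to the $E_i$;

(b) the projections to $\bar\Pi$ of any three basic classes satisfy
$$(\bar x-\bar y)\cdot(\bar x-\bar z)\ge0. \tag{2.2}$$

Since $x\cdot E_i$ is odd, (a) implies that every basic class has the form
$$x=\bar x+\sum_i\pm E_i,\qquad \bar x^2=c:=c_1^2+k .$$
Thus $c$ plays the role of $c_1^2$ of a minimal model. Condition (b) is the triangle inequality for the integers $(\bar x-\bar y)^2/4$. Replacing $x$ by $-x$ gives the symmetric form
$$(\bar x+\bar y+\bar z)^2\ge c. \tag{2.3}$$

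If $X$ is minimal symplectic and $x$ is the canonical class, then $(x-y)/2$ and $(x-z)/2$ are represented by holomorphic curves [8]. In that case (2.2) says that these curves meet non-negatively.

The condition does not follow from (2.1), the linear sum rules and the pairwise bound $|x\cdot y|\le c_1^2$. For example, take an even form with $\chi_h=3$ and $c_1^2=8$, and consider twice the six roots of an $A_2$ sublattice. This hexagon passes those three tests but violates (2.3).

## 3. Two theorems about basic classes

The first theorem produces new basic classes from old ones. It is proved in section 5.

**Theorem 3.1** (Exchange rule). *Let $y_0,y_1,z_0,z_1$ be basic classes, and let $\delta,\epsilon\in H^2(X;\mathbb Z)$ satisfy $y_1-y_0=2(\epsilon-\delta)$. Suppose that*
$$\nu:=\tfrac12\big[(z_0-y_0)\cdot\delta-(z_1-y_0)\cdot\epsilon\big]>0 .$$
*Then there is a pair $(s,t)\neq(0,0)$ of integral classes, with $s\cdot\delta\le s^2$ and $t\cdot\epsilon\le t^2$, such that the four classes*
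$$y_0+2(t-s),\qquad y_1-2(t-s),\qquad z_0+2s,\qquad z_1-2t \tag{3.1}$$
*are basic.*

**Theorem 3.2.** *Every $X$ as in section 2 is non-obtuse.*

*Proof.* Take a vertex $x$ of $\Pi$ and an edge at $x$. Among the other basic classes on this edge, let $x-2D$ be the nearest to $x$. We call $D$ an *edge class at $x$*. By (2.1), $x\cdot D=D^2$.

Two basic classes with sum $2x-2D$ must lie on the edge, so they are $x$ and $x-2D$. Likewise, two basic classes with sum $2x$ both equal $x$.

*Step 1: $D^2\ge-1$.* Let $j>0$ be the divisibility of $D$, and choose $\delta=\epsilon$ with $D\cdot\delta=j$. Apply Theorem 3.1 with $y_0=y_1=z_0=x$ and $z_1=x-2D$, for which $\nu=j$. The first two classes in (3.1) force $s=t$, and the last two force $s=-D$. Hence $-j\le D^2$. As $j^2$ divides $D^2$, we get $D^2\ge-1$.

*Step 2: if $z$ is a vertex and $z\cdot D>D^2$, then $z+2D$ is basic.* Choose an integral class $u$ with $u\cdot z>u\cdot z'$ for all other basic classes $z'$. Apply Theorem 3.1 with
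$$y_0=x,\quad y_1=x-2D,\quad z_0=z_1=z,\quad \epsilon=nu,\quad\delta=\epsilon+D .$$
Here $\nu=\frac12(z-x)\cdot D>0$. For large $n$, every nonzero $t$ with $z-2t\in\mathcal B$ has $t\cdot\epsilon>t^2$. So $t=0$. The first two classes in (3.1) then force $s=D$, and the third is $z+2D$.

*Step 3: the two kinds of edges.* In the situation of Step 2, (2.1) gives $z\cdot D=-D^2$, and therefore $D^2<0$. Consequently
$$D^2\ge0\ \Longrightarrow\ (x-z)\cdot D\ge0\quad\text{for all }z\in\Pi. \tag{3.2}$$

Now let $D^2=-1$. The number $z\cdot D$ is odd. Applying Step 2 to $z$ or $-z$, we see that every vertex has $z\cdot D=\pm1$, and that its reflection in $D^\perp$ is basic. Thus $\Pi$ is the sum of $[-D,D]$ and a polytope in $D^\perp$. In particular, every edge is parallel or orthogonal to $D$.

It follows that the edge classes of square $-1$ form a set $\{\pm E_1,\dots,\pm E_k\}$ with the $E_i$ orthogonal, and that (a) holds.

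*Step 4: all triples.* Let $v$ be a vertex of $\bar\Pi$, and let $u,w\in\bar\Pi$. Then $v-u$ is a non-negative combination of edge classes at $v+\sum E_i$ which are orthogonal to the $E_i$. These have non-negative square, so (3.2) gives $(v-u)\cdot(v-w)\ge0$. Since $v^2=c$, this reads
$$c-v\cdot u-v\cdot w+u\cdot w\ge0 .$$
The left side is affine in $v$, so the inequality holds for every $v\in\bar\Pi$. At $v=\bar x$ it is (2.2). ∎

## 4. Bounds on the number of basic classes

In [1] the number of basic classes is bounded below by topological data, and above only by Riemannian data. Knot surgery produces arbitrarily many basic classes in one homeomorphism type [11], by translating them along a null direction. We now count them modulo such directions.

Let $L$ be the real span of $\mathcal B$, let $N=L\cap L^\perp$, and put $\rho=\dim L/N\le b_2$.

**Theorem 4.1.** *If $x,y\in\mathcal B$ and $(\bar x-\bar y)^2=0$, then $\bar x-\bar y$ is orthogonal to every basic class. The basic classes lie in at most $2^\rho$ cosets of $N$. Equality holds only if their images in $L/N$ are the vertices of a parallelotope.*

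*In particular, if no two basic classes have a difference of square zero, then $|\mathcal B|\le2^{b_2}$.*

*Proof.* Applying (2.2) at $x$ and at $y$ gives
$$(\bar x-\bar y)\cdot y\ \le\ (\bar x-\bar y)\cdot z\ \le\ (\bar x-\bar y)\cdot x\qquad(z\in\mathcal B).$$
The outer terms differ by $(\bar x-\bar y)^2$. If this vanishes, the middle term is constant on $\mathcal B=-\mathcal B$, hence zero.

Suppose $x-y\notin N$. Then some linear function on $L/N$, nonconstant on $\mathcal B$, attains its maximum over $\mathcal B$ at $x$ and its minimum at $y$. Indeed, pair with $\pm E_i$ if $x\cdot E_i\ne y\cdot E_i$ for some $i$, and with $\bar x-\bar y$ otherwise.

Danzer and Grünbaum [12] proved that a finite set affinely spanning $\mathbb R^\rho$ with this property has at most $2^\rho$ points, with equality only for the vertices of a parallelotope. ∎

The bound is attained by the $k$-fold blowup of a simply connected minimal surface of general type with $p_g>0$, where $\rho=k+1$.

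Recall from [1] that $X$ is of *superconformal simple type* (SST) if
$$\sum_x(-1)^{(\upsilon^2+\upsilon\cdot x)/2}\,SW(x)f(x)=0$$
for every polynomial $f$ of degree at most $\chi_h-c_1^2-4$. Here $\upsilon$ is an integral lift of $w_2(X)$.

**Corollary 4.2.** *We have $c_1^2\ge-k$ and $|\mathcal B|\ge 2^{-c_1^2}$. If $X$ is spin, then $c_1^2\ge0$. If $X$ is SST and $(\bar x-\bar y)^2\ne0$ whenever $\bar x\ne\bar y$, then*
$$c_1^2+k\ge\tfrac12(\chi_h-3).$$

*Proof.* Taking $y=z=-x$ in (2.2) gives $c\ge0$. The polytope $\Pi$ has at least $2^k$ vertices, and $k=0$ for an even form. This proves the first two sentences.

For the last, fix $x\in\mathcal B$. For $y\in\mathcal B$, the integer $(\bar x-\bar y)^2/4=(c-\bar x\cdot y)/2$ lies between $0$ and $c$. So
$$f(y)=\prod_{j=1}^c(c-2j-\bar x\cdot y)\ \prod_{i=1}^kE_i\cdot(x+y)$$
vanishes at every basic class except $x$. SST forces $c+k\ge\chi_h-c_1^2-3$, which is the claim. ∎

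## 5. Quiver monopoles and the exchange rule

### 5.1. The equations

Fix the data of Theorem 3.1, a metric, and a nonzero self-dual harmonic form $\omega$. For a *level* $\ell=(\ell_1,\ell_2)\in\mathbb Z_{\ge0}^2$, let $V,W$ be Hermitian bundles of rank two with
$$c_1(V)=\delta,\quad c_1(W)=\epsilon,\quad c_2(V)=-\ell_1,\quad c_2(W)=-\ell_2 .$$
Put $\mathfrak g=\mathfrak u(V)\oplus\mathfrak u(W)$, and let $\iota=(i,i)$ in its centre.

A configuration consists of a pair $A$ of unitary connections on $V,W$ and a section $\Phi=(\Psi,\Phi_V,\Phi_W)$ of
$$R=\big(S^+_{y_0}\otimes\mathrm{Hom}(V,W)\big)\oplus\big(S^+_{z_0}\otimes V\big)\oplus\big(S^+_{z_1-2\epsilon}\otimes W\big).$$
The spinor bundles carry fixed connections. The gauge group is the full unitary gauge group of $V$ and $W$.

Write the Weitzenböck formula as $D_A^*D_A=\nabla_A^*\nabla_A+\mathcal R+F_A^+\cdot$, with $\mathcal R$ independent of $A$. Define $\mu(\Phi)\in\Lambda^+\otimes\mathfrak g$ by $\langle\mu(\Phi),F\rangle=\langle F\cdot\Phi,\Phi\rangle$. For $r\ge1$ we study
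$$\big(D_A\Phi,\ F_A^+-\mu(\Phi)+r\,\omega\otimes\iota\big)=p(A,\Phi), \tag{5.1}$$
where $p$ is a perturbation defined in 5.3. The circle acts by multiplying $\Phi_W$.

A *grading* is a pair of orthogonal decompositions $V=V_0\oplus V_1$ and $W=W_0\oplus W_1$ such that $\Psi$ maps $V_i$ to $W_i$, $\Phi_V$ takes values in $V_0$, and $\Phi_W$ takes values in $W_1$.

A configuration is *split of type $\tau=(s,t)$* if it has a parallel grading by line bundles with $c_1(V_0)=s$ and $c_1(W_0)=t$. Its level is then $(s^2-s\cdot\delta,\ t^2-t\cdot\epsilon)$, and its four spinor components belong to the $\mathrm{Spin}^c$ structures (3.1).

We compute the index of (5.1) at a split configuration of type $(0,0)$.

- The diagonal fields contribute zero, by (2.1).
- The off-diagonal connections have complex index $-\delta^2-\epsilon^2-4\chi_h$.
- The remaining spinors lie in $y_0+2\epsilon$, $y_0-2\delta$, $z_0+2\delta$ and $z_1-2\epsilon$. For basic $x$, the complex Dirac index of $x+2a$ is $\chi_h+\frac12(a^2+x\cdot a)$.

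These complex indices sum to $\nu$. Lowering either $c_2$ by one changes the real index by $-8+6$. So the real index at level $\ell$ is
$$2\nu-2(\ell_1+\ell_2). \tag{5.2}$$

### 5.2. The moment map

We work in one fibre. The components of $\phi\in R$ and their adjoints are endomorphisms of $E=\mathbb C\oplus V\oplus W$. Let $E'$ be the subspace they generate from $\mathbb C$. We call $\phi$ *cyclic* if $E'=E$.

**Lemma 5.1.** *There is $\kappa>0$ with the following property. If $0\ne e\in\Lambda^+$ and $|\mu(\phi)-e\otimes\iota|\le\kappa|e|$, then $|\phi|^2\le|e|/\kappa$, $\phi$ is cyclic, and every grading of $\phi$ is by lines.*

*Proof.* Clifford multiplication by $\Lambda^+$ gives a quaternionic structure $I_1,I_2,I_3$ on $R$ commuting with $\mathfrak g$. Up to a constant, the components of $\mu(\phi)$ are $\langle I_a\xi\phi,\phi\rangle$ for $\xi\in\mathfrak g$. We have
$$2\langle I_a\xi\phi,\eta\phi\rangle=\langle I_a[\xi,\eta]\phi,\phi\rangle .$$
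So if $\mu(\phi)$ is central, the spaces $\mathfrak g\phi$ and $I_a\mathfrak g\phi$ are mutually orthogonal. If $\mu(\phi)=0$, they are also orthogonal to $\mathbb H\phi$. Note too that $\xi\phi=0$ implies $\xi|_{E'}=0$.

*Zeros of $\mu$.* Let $\mu(\psi)=0$ and $\psi\ne0$. Decompose $E$ into $E'$ and irreducible invariant summands. Consider a summand on which $\psi\neq0$, meeting $V$ and $W$ in dimensions $a$ and $b$. We count quaternionic dimensions.

For a summand other than $E'$, the stabilizer consists of scalars, so $(a^2+b^2-1)+1\le ab$. This is impossible. For $E'$ we get $a^2+b^2+1\le a+b+ab$, which forces $a=b=1$.

*Boundedness.* Suppose that $\mu(\phi_n)\to e\otimes\iota\ne0$ and $|\phi_n|\to\infty$. We may assume $\phi_n/|\phi_n|\to\psi$, a zero of $\mu$. Move $\phi_n$ to the point of its $U(V)\times U(W)$ orbit nearest to $\psi$, so that $\phi_n\perp\mathfrak g\psi$.

Let $h\in\mathfrak g$ be $i$ times the projection onto the complement of the space $E'$ of $\psi$. It acts on $R$ and $\mathfrak g$ with weights $0,\pm1$. Write $R=R_0\oplus R_1$ and $\mathfrak g=\mathfrak g_0\oplus\mathfrak g_1$ for the kernels of $h$ and their complements.

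The real dimensions of $\mathfrak g_1$ and $R_1$ are $4$ and $16$, and $\xi\mapsto\xi\psi$ is injective on $\mathfrak g_1$. Hence $R_1=\mathbb H\,\mathfrak g_1\psi$. Write $\phi_n=\phi_n^0+\phi_n^1$. For $\xi\in\mathfrak g_1$,
$$\langle\xi\psi,\phi^1_n\rangle=0,\qquad 2\langle I_a\xi\phi_n^0,\phi_n^1\rangle=\langle I_a\xi\phi_n,\phi_n\rangle=O(1).$$
Since $\phi_n^0/|\phi_n|\to\psi$, it follows that $\phi_n^1\to0$. Then $\langle I_ah\phi_n,\phi_n\rangle\to0$, which contradicts $\langle\iota,h\rangle\neq0$.

By homogeneity and compactness, it remains to prove the last two assertions when $\mu(\phi)=e\otimes\iota$ exactly.

*Cyclicity.* Define $h$ as above, now using $\phi$. Then $h\phi=0$, so $\langle\iota,h\rangle=0$, and so $h=0$.

*Gradings.* Let $a_i=\dim V_i$ and $b_i=\dim W_i$. The dimension count for $\mathfrak u(V_i)\oplus\mathfrak u(W_i)$ gives
$$a_0^2+b_0^2\le a_0+a_0b_0,\qquad a_1^2+b_1^2\le b_1+a_1b_1 .$$
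So all four dimensions are at most one, and hence equal to one. ∎

### 5.3. Perturbations and compactness

Configurations are of class $L^2_5$. Let $G_A=(1+\nabla_A^*\nabla_A)^{-1}$ on sections of $E$. By the maximum principle, it does not increase the sup norm.

Let $\beta$ be a smooth section of the dual of one of the three spinor bundles, and put
$$T_\beta=(1+|\Phi|^2)^{-1}\beta(\Phi)\in\mathrm{End}\,E .$$
A *short word* is a section of $E$ obtained from $1\in\mathbb C$ by applying at most four of the operators $G_A,T_\beta,T_\beta^*$. A *word* is a short word $\sigma$, or $G_A(f\sigma)$ for a smooth function $f$.

We let $\beta$ and $f$ range over countable $C^\infty$-dense sets and list the words as $\chi_1,\chi_2,\dots$. Words are multilinear in these data. We rescale each by a constant, so that a bound uniform in data of unit $C^6$ norm holds for $\chi_j$ with a factor $2^{-j}$. Words are gauge equivariant and have circle weight between $-4$ and $4$.

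Call a configuration *full* if its short words span some fibre of $E$. This holds if $\Phi$ is cyclic at some point.

The words of a full configuration span *every* fibre. Indeed, suppose $v\in E_x$ is orthogonal to all of them. Then the Green's section $G_A(v\delta_x)$ vanishes on the open set where the short words span. By unique continuation [13] it vanishes off $x$, so $v=0$. In particular, the gauge group acts freely on full configurations.

The same argument, applied successively to $V_0,W_0$ and to $W_1,V_1$, shows that a split configuration with four nonzero spinor components is full.

Let $\mathcal S$ be the sum of $\Lambda^+\otimes\mathbb C$ and the three negative spinor bundles. The left side of (5.1) is a section of a real subbundle of $\mathcal S\otimes\mathrm{End}\,E$. Let $\mathrm{pr}$ be the orthogonal projection onto it. Let $\mathcal P$ be the Hilbert space of square-summable families $p_{jk}\in L^2_4(\mathcal S)$, and set
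$$p(A,\Phi)=\mathrm{pr}\sum_{j,k}p_{jk}\otimes\chi_j\chi_k^* .$$
This is smooth, has compact derivative in $(A,\Phi)$, and satisfies $\sup|p(A,\Phi)|\le C\|p\|$. We let the circle act on $\mathcal P$, with finitely many weights, so that (5.1) is equivariant.

At a full configuration, $p\mapsto p(A,\Phi)$ is onto. So the full solutions $([A,\Phi],p)$ of level $\ell$ form a Hilbert manifold $\mathcal Z_\ell$. The projection $\pi:\mathcal Z_\ell\to\mathcal P$ is Fredholm of index (5.2). Its determinant line is orientable, by [16] for the anti-self-duality operators and by complex linearity for the Dirac operators. We fix an orientation.

**Lemma 5.2.** *Fix $r$. A sequence of solutions with $p_n\to p$ and $\|\Phi_n\|_{L^2}$ bounded has a subsequence of constant level $\ell$ which converges, modulo gauge and off a finite set, to a solution for $p$ of level $\ell'\ge\ell$. The words converge too. If $\ell'=\ell$, the convergence holds on all of $X$.*

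*Proof.* The right side of (5.1) is uniformly bounded. Pair the Weitzenböck formula with $|\Phi|^{2a}\Phi$. The term $|\mu(\Phi)|^2$ has the favourable sign, so Kato's inequality and Moser iteration bound $\sup|\Phi_n|$ independently of $A_n$. Thus $F^+_{A_n}$ is uniformly bounded. The Chern–Weil formula then bounds the level and $\|F_{A_n}\|_{L^2}$.

Now follow the proof of Uhlenbeck compactness [14, §4.4]. Away from finitely many points of curvature concentration, Coulomb gauges bound $A_n$ in $L^q_1$ for all finite $q$. The spinors and words are bounded and satisfy local elliptic equations. Bootstrapping gives convergence in $L^2_{5,\mathrm{loc}}$.

The limit connection has finite energy, so it extends across each puncture as an $L^2_1$ connection [15, Theorem 2.1]. Since $F^+$ is bounded, it lies in every $L^q_1$ in Coulomb gauge. The bounded limits of the spinors and words satisfy their equations weakly across the punctures. Hence the limiting words are the words of the limit, and the limit is an $L^2_5$ solution.

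Only anti-self-dual curvature can concentrate. So neither $c_2$ increases, and one of them decreases if there is any concentration. ∎

Topologize $\mathcal Z=\bigsqcup_\ell\mathcal Z_\ell$ by convergence of $p$ together with $L^1$ convergence of
$$|\Phi|^2,\qquad\langle\chi_j,\chi_k\rangle,\qquad\langle\Phi\chi_j,\chi_k\rangle,\qquad\langle\nabla_A\chi_j,\chi_k\rangle . \tag{5.3}$$
These data determine a full configuration up to isomorphism, so $\mathcal Z$ is a separable metrizable space. It does not record the positions of bubbles.

In Lemma 5.2 the data (5.3) converge, since they are bounded in $L^2$ and converge off a finite set. Conversely, take a sequence of solutions whose data and perturbations converge to those of $z\in\mathcal Z$. By the lemma it subconverges to $z$, and it is therefore eventually full. We conclude that:

- each $\mathcal Z_\ell$ has its usual topology, and $\mathcal Z_0$ is open;
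- every point of $\mathcal Z$ has a closed neighbourhood on which $\pi$ is proper.

### 5.4. A compact part of the moduli space

Because $\mu$ has nontrivial zeros, the usual argument gives no bound on $\Phi$. For large $r$ there is a gap in its norm instead. Unmarked norms of fields are $L^2$ norms.

**Lemma 5.3.** *There is $M$ such that, for large $r$, for $\|p\|\le1$ and at all levels:*

*(a) every split solution has $\|\Phi\|^2\le Mr$;*

*(b) every solution with $\|\Phi\|^2\le Mr$ has $\|\Phi\|^2\le(M-1)r$, and satisfies the hypothesis of Lemma 5.1, with $e=r\omega$, at some point.*

*Proof.* Since $\omega$ is closed, $\int\langle F_A^+,\omega\otimes\iota\rangle$ depends only on $(\delta+\epsilon)\cdot[\omega]$. Integrating the Weitzenböck formula and using (5.1) therefore gives
$$\|\nabla_A\Phi\|^2+\|\mu(\Phi)-r\omega\otimes\iota\|^2\le C(\|\Phi\|^2+r), \tag{5.4}$$
with $C$ independent of $r$ and $\ell$.

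The four components of a split spinor have linearly independent $U(1)^4$ charges. So $|\Phi|^2\le C|\mu(\Phi)|$ for such a spinor, and (5.4) gives (a). Enlarge $M$ so that $M\ge\|\omega\|_{L^1}/\kappa+2$.

Suppose $\|\Phi\|^2\le Mr$. Let $U$ be the set where $|\mu(\Phi)-r\omega\otimes\iota|>\kappa r|\omega|$. By (5.4), $\int_U|\omega|^2=O(1/r)$. The zeros of $\omega$ have measure zero, by unique continuation. So $\mathrm{vol}\,U\to0$ uniformly as $r\to\infty$.

By (5.4) and the Kato and Sobolev inequalities, $\|\Phi\|_{L^4}^2\le C'r$. Lemma 5.1 applies almost everywhere outside $U$, and so
$$\|\Phi\|^2\le r\|\omega\|_{L^1}/\kappa+C'r\,(\mathrm{vol}\,U)^{1/2}\le(M-1)r$$
for large $r$. ∎

Fix such an $r$. Let $\mathcal K$ be the set of solutions with $\|p\|<1$ and $\|\Phi\|^2\le Mr$. They are all full. The set $\mathcal K$ is open in $\mathcal Z$ and proper over the open unit ball of $\mathcal P$.

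### 5.5. The fixed points

Let $\mathcal P^0$ be the fixed subspace of $\mathcal P$. At a fixed point of $\mathcal Z$, the circle acts through parallel gauge transformations. Their weight spaces form a grading, since the words span $E$ and lie in weights $0$ and $1$. By Lemmas 5.1 and 5.3, the fixed points in $\mathcal K$ are exactly the split solutions with $p\in\mathcal P^0$ and $\|p\|<1$.

Let $F_\tau\subset\mathcal Z$ be the manifold of full split solutions of type $\tau$ with $p\in\mathcal P^0$. It is open in the fixed set. Indeed, each summand of the grading is spanned by words of the corresponding weight, so ranks and first Chern classes are eventually constant along a convergent sequence.

Let $\mathcal C_\tau$ be the product of the spaces $\mathcal C_x$ over the four classes (3.1). The four charges form a basis of the character lattice of $U(1)^4$. So $\mathcal C_\tau$ is the space of full split configurations of type $\tau$ modulo gauge.

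By averaging over the circle, $\mathcal P^0$ maps onto the diagonal part of the target of (5.1) at each such configuration. Hence $F_\tau\to\mathcal C_\tau$ is an affine bundle, and in particular **a homotopy equivalence**.

Choose a common regular value $p_0$ of the maps $F_\tau\to\mathcal P^0$, with $\|p_0\|<1$. The fibres $M_\tau$ are closed oriented manifolds, and only finitely many are nonempty.

**Lemma 5.4.** *The class $[M_\tau]\in H_*(F_\tau;\mathbb Q)$ vanishes unless all four classes (3.1) are basic. In that case $M_\tau$ is finite, and its signed count is, up to sign, the product of their Seiberg–Witten invariants.*

*Proof.* We may compute in $\mathcal C_\tau$. For $p=0$ the split equations are
$$D\phi_a=0,\qquad F_a^+=\sum_bC_{ab}\big(q(\phi_b)-\eta_b\big),\qquad a,b=1,\dots,4 .$$
Here $q$ is the Seiberg–Witten quadratic map, the $\eta_b$ are self-dual forms, and $(C_{ab})$ is the positive definite Gram matrix of the charges. By Lemma 5.3, no component $\phi_b$ vanishes identically as $p$ moves from $p_0$ to $0$.

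Next deform $(C_{ab})$ linearly to the identity. The maximum principle bounds $\sum|\phi_a|^2$, so compactness persists. A solution with $\phi_b\equiv0$ prescribes the harmonic part of $\eta_b$. Since $b_2^+>1$, a generic path of forms $\eta_b$ avoids such solutions.

Thus $[M_\tau]$ is, up to sign, the product of the classes of four Seiberg–Witten moduli spaces. Now use (2.1). ∎

### 5.6. Proof of Theorem 3.1

Suppose the theorem fails. Then $[M_\tau]=0$ for all $\tau\ne0$ of non-negative level, while the signed count $\#M_0$ is nonzero. We use Čech cohomology with rational coefficients.

*Step 1: finitely many parameters.* For $\tau\neq0$, the manifold $M_\tau$ bounds a rational chain in $F_\tau$ with compact image $\Gamma$. Choose increasing finite-dimensional subspaces $P_n\ni p_0$ of $\mathcal P^0$ with dense union.

For large $n$, the map $F_\tau\to\mathcal P^0/P_n$ is a submersion on a fixed neighbourhood of $\Gamma$, with uniformly bounded right inverses. It also tends to zero uniformly on $\Gamma$. Lifting the straight segments to the origin therefore pushes the chain into its zero set, leaving $M_\tau$ fixed.

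Fix one $n$ that works for all $\tau$. Let $F'_\tau$ be the open part of $F_\tau\cap\pi^{-1}(P_n)$ where $F_\tau\to\mathcal P^0$ is transverse to $P_n$. It is an oriented finite-dimensional manifold. For $\tau\ne0$, the class of $M_\tau$ vanishes in it.

Add to $P_n$ a finite-dimensional invariant subspace $P'$ without fixed vectors, so that $\pi:\mathcal Z_0\to\mathcal P$ is transverse to $P=P_n\oplus P'$ along $M_0$. Put $Y=\pi^{-1}(P)\subset\mathcal Z$. This is a locally compact circle space. Near $M_0$ it is an oriented manifold of dimension $\dim P+2\nu$.

*Step 2: localization.* Let $m$ generate $H^2(BS^1)$. Pull back the equivariant Thom class of $p_0\in P$ to $Y\cap\mathcal K$, and extend it by zero. By properness, this defines a compactly supported class $\theta\in H^{\dim P}_{S^1,c}(Y)$.

The restriction of $\theta$ to the fixed set is $e(P')$ times the sum of the Poincaré duals of the $M_\tau$ in the open subsets $F'_\tau$. By Step 1, only $\tau=0$ survives.

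For $z\in M_0$, let $[z]$ be its equivariant Thom class in $Y$, and let $N_z$ be the normal space to the fixed set. The virtual representation $N_z-P'$ is the index of the off-diagonal deformation operator. It has complex dimension $\nu$. It is independent of $z$, and so is the comparison of orientations, because $\mathcal C_{(0,0)}$ is connected.

Hence there is a rational number $\lambda\ne0$ such that
$$\alpha=m^\nu\theta-\lambda\sum_{z\in M_0}\mathrm{sign}(z)\,[z]$$
restricts to zero on the fixed set.

So $\alpha$ comes from a class with compact support in the complement of the fixed set. On a compact circle space without fixed points, $m$ is nilpotent. Therefore $m^J\alpha=0$ for some $J$.

Restrict this identity to $Y_J=Y\times_{S^1}S^{2J+1}$. There $m^{J+\nu}=0$, **because $\nu>0$**. Also, $m^J[z]$ is the class of a point at which $Y_J$ is transversely cut out. We obtain
$$\sum_{z\in M_0}\mathrm{sign}(z)\,[\mathrm{pt}_z]=0\quad\text{in }H_c^d(Y_J),\qquad d=\dim P+2\nu+2J. \tag{5.5}$$

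*Step 3: counting the points.* For an equivariant map $g:P\times S^{2J+1}\to\mathcal P$, put
$$Y(g)=\{(z,p,u)\in\mathcal Z\times P\times S^{2J+1}:\ \pi(z)=g(p,u)\}/S^1 .$$
Then $Y_J=Y(g_\infty)$, where $g_\infty(p,u)=p$.

The circle acts freely on $S^{2J+1}$. So the Sard–Smale theorem gives equivariant maps $g_i\to g_\infty$, converging in $C^1$, which are transverse to $\pi$ on every $\mathcal Z_\ell$. Since $\pi$ is locally proper, the total space $\hat Y$ of the family $Y(g_i)$, $i\le\infty$, is locally compact.

The transverse points in (5.5) persist for large $i$, so the left side of (5.5) extends to a class in $H^d_c(\hat Y)$. By the exact sequence
$$\bigoplus_{i<\infty}H^d_c(Y(g_i))\longrightarrow H^d_c(\hat Y)\longrightarrow H^d_c(Y(g_\infty)),$$
relation (5.5) also holds in $Y(g_i)$ for large $i$.

The level zero part of $Y(g_i)$ is open and is an oriented $d$-manifold. By (5.2), its complement is a countable union of manifolds of dimension at most $d-2$. The complement therefore has covering dimension at most $d-2$, and removing it does not change $H^d_c$.

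So we may integrate (5.5) over the level zero part. This gives $\#M_0=0$, a contradiction. Theorem 3.1 follows. ∎

## 6. The superconformal point behind the inequality

The following picture is heuristic. Equations (5.1) belong to a twisted $\mathcal N=2$ theory with gauge group $U(2)\times U(2)$, one bifundamental hypermultiplet, and one fundamental for each factor. The term $r\omega$ is a Fayet–Iliopoulos parameter, and $m$ is the difference of the two fundamental masses.

In the vacuum selected by $\omega$, one expects the Seiberg–Witten curve to split into three components,
$$w=1,\qquad w=\frac{u-m_1}{\Lambda_1},\qquad w=\frac{(u-m_1)(u-m_2)}{\Lambda_1\Lambda_2}.$$
They meet in four nodes. Each node carries a massless monopole, and hence one of the four classes (3.1).

When $m_1+\Lambda_1=m_2+\Lambda_2$, three nodes merge into an ordinary triple point. This is the singularity of the superconformal point of $SU(2)$ with three flavours [17], whereas the sum rules of [1] come from a cusp. A triple of basic classes should contribute a power of the distance to this point, with exponent proportional to $(x+y+z)^2-c_1^2$. If no cancellation occurs, regularity requires this exponent to be non-negative. The exchange rule plays the part of this requirement in our proof, and the exceptional classes account for the cancellations that do occur.

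We have not treated manifolds with $H_1\neq0$. The method gives no upper bound on $c_1^2$, and it says nothing about manifolds without basic classes, so it does not reach the Bogomolov–Miyaoka–Yau or $11/8$ conjectures. We also do not know whether the intersection form is always positive semidefinite on the span of the classes $\bar x$, as it is for complex surfaces.
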